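# Realization of resurgent perverse sheaves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every locally finite algebraic system of alien differential equations has a solution in endlessly continuable series. There may be countably many unknowns, the singularities may be dense, and the Stokes data may grow arbitrarily fast. We deduce that the abstract resurgence proposed by Kapranov and Soibelman is realized by actual functions. Resurgent functions form an injective cogenerator in a tensor category of perverse sheaves with dense singularities, and every formal point of a finitely generated commutative algebra in this category is a limit of resurgent points. In particular, all stability data on a Poisson torus, analytic or not, are the Stokes data of resurgent series. We also characterize the field of resurgent Puiseux series, with its alien derivatives, by an algebraic universal property.

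**Contents.** 0. Introduction. 1. Generalized perverse sheaves and resurgent functions. 2. Alien differential equations: existence theory. 3. Realization theory: sheaves, algebras and fields.

## 0. Introduction

Écalle's theory of resurgence [É1] records the singularities of the Borel transform of a divergent series by means of derivations $\Delta_\omega$, the alien derivatives. One usually starts from a series and finds the equations satisfied by its alien derivatives. In wall-crossing theory the equations come first, and it is not clear that any series satisfies them.

Kapranov and Soibelman [KS] proposed to regard such equations as commutative algebras in a category of perverse sheaves on the Borel plane, with additive convolution as the tensor product. They developed the formalism for finitely many singularities, and asked for a category allowing dense ones and for "cluster" objects in it attached to stability data. They compared their algebras to abstract fields, given without an embedding into $\mathbb C$. The comparison leads to a basic question: do resurgent functions play the role of $\mathbb C$?

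The goal of this paper is to show that they do. Our main result, Theorem 2.1.2, is an existence theorem for nonlinear alien differential equations. Here is its simplest case. Let $\Omega\subset\mathbb C\setminus\{0\}$ have finitely many points in each disc, and let $P_\omega:\mathbb C^n\to\mathbb C^n$, $\omega\in\Omega$, be arbitrary polynomial maps. Then the system
$$\Delta_\omega y=P_\omega(y)\quad(\omega\in\Omega),\qquad \Delta_\omega y=0\quad(\omega\notin\Omega)$$
has a resurgent solution $y\in\mathbb C[[z^{-1}]]^n$ with any prescribed finite jet. The general theorem allows algebraic right-hand sides, resurgent coefficients and countably many unknowns. It has the following consequences.

- The generalized perverse sheaves of countable dimension, as defined in §1.1, are exactly the subobjects of countable dimension of the sheaf of resurgent functions. That sheaf is injective (Theorem 3.1.1).
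- For a finitely generated commutative convolution algebra, the only obstruction to a realization by resurgent functions is the formal one coming from local monodromy (Theorem 3.2.1). In particular, cluster perverse sheaves exist and are realized for all stability data (Corollary 3.2.2).
- The resurgent Puiseux series form the unique universal homogeneous field with alien derivatives of the cardinality of the continuum (Theorem 3.3.1). For any finite set of alien derivatives, the first order theory of this field is decidable (Corollary 3.3.2).

The realization theorems known to us require the Stokes data to converge. This is so for the theorem of Malgrange and Sibuya [Si] and for its nonlinear versions [MR]. Écalle solved alien equations formally by expansions in resurgence monomials [É1], and made such expansions converge for admissible invariants of local analytic objects [É2]. For stability data the relevant Riemann–Hilbert problem appears in [GMN, Br]. Kontsevich and Soibelman [KoSo2] conjectured the resurgence of certain specific series attached to *analytic* stability data. Our question is existence for all data. Stability of resurgent series under products and implicit functions is known [CNP, KaSa]; see also [Ni]. We recover what we need of it along the way.

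As in [CNP], we replace Borel sums by functions defined modulo those that decay faster than every exponential. We then solve a sequence of truncated nonlinear gluing problems of Malgrange–Sibuya type, on regions receding to infinity. Each solution is close enough to the previous one for the pieces to assemble into a single sum. Going further out absorbs any growth of the data.

Throughout, "resurgent" means endlessly continuable with regular singularities. We impose and obtain no growth condition at infinity in the Borel plane, so Borel summability is not asserted. We do not treat the Chern–Simons and Hall algebra examples of [KS].

There are three chapters. Chapter 1 introduces the category (§1.1) and the resurgent functions (§1.2), and proves a criterion for resurgence (§1.3). Chapter 2 states the existence theorem (§2.1), reduces it to a gluing problem (§2.2) and solves that problem (§2.3). Chapter 3 applies it to sheaves (§3.1), algebras (§3.2) and fields (§3.3).

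## 1. Generalized perverse sheaves and resurgent functions

### 1.1. Alien modules and generalized perverse sheaves

**Notation.** Let $\widetilde{\mathbb C}$ be the Riemann surface of the logarithm, and let $\dot\omega\in\mathbb C^*$ be the image of $\omega\in\widetilde{\mathbb C}$. We omit the dot when no confusion can arise. Call $\omega$ *principal* if $0\le\arg\omega<2\pi$. For a word $\boldsymbol\omega=(\omega_1,\dots,\omega_r)$ put
$$\Delta_{\boldsymbol\omega}=\Delta_{\omega_r}\cdots\Delta_{\omega_1},\qquad \|\boldsymbol\omega\|=\sum|\omega_k|,\qquad \dot{\boldsymbol\omega}=\sum\dot\omega_k .$$
We call $\|\boldsymbol\omega\|$ the *length* of the word. Let $\ell_\theta=e^{i\theta}\mathbb R_{\ge0}$.

**Definition 1.1.1.** An *alien module* is a complex vector space $M$ with a locally finite automorphism $T$ and operators $\Delta_\omega$, $\omega\in\widetilde{\mathbb C}$, such that $\Delta_\omega T=T\Delta_{\omega e^{2\pi i}}$ and the following condition holds.

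(F) For each $v\in M$ and $L>0$, the letters of the words $\boldsymbol\omega$ with $\|\boldsymbol\omega\|\le L$ and $\Delta_{\boldsymbol\omega}v\neq0$ have only finitely many images in $\mathbb C^*$.

By (F) and the local finiteness of $T$, the vectors $T^m\Delta_{\boldsymbol\omega}v$ with $\|\boldsymbol\omega\|\le L$ span a finite-dimensional space. Alien modules form an abelian symmetric monoidal category, in which $T$ acts diagonally and $\Delta_\omega$ acts by the Leibniz rule. An *alien algebra* is an algebra in this category.

**Definition 1.1.2.** A *generalized perverse sheaf* is a graded alien module $\Phi=\bigoplus_{a\in\mathbb C}\Phi_a$, with $T$ of degree $0$ and $\Delta_\omega$ of degree $\dot\omega$. *Convolution* is the graded tensor product.

Here $\Phi_a$ is the space of vanishing cycles at $a$, and $T$ is its monodromy. By [KS, §§2.2–2.3], the finite-dimensional objects form the localized category $\overline{\mathrm{Perv}}(\mathbb C)$ with its usual convolution, up to conventions on orientation. In general the set of $a$ with $\Phi_a\ne0$ can be dense. The definition will be justified in §3.1, where we also recover the transports along curvilinear paths.

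**Stokes operators.** For $\phi\in\mathbb R$ define $\mathrm{St}_\phi$ and $\Delta^+_\omega$ by the formal identity
$$\mathrm{St}_\phi=\exp\Big(\sum_{\arg\omega=\phi}e^{-\omega z}\Delta_\omega\Big)=1+\sum_{\arg\omega=\phi}e^{-\omega z}\Delta_\omega^+. \tag{1.1.3}$$
For $0\le\theta'-\theta<\pi$, let $S_{\theta,\theta'}$ be the product of the $\mathrm{St}_\phi$ over $\phi\in[\theta,\theta')$, with smaller $\phi$ acting first. Put $S_{\theta',\theta}=S_{\theta,\theta'}^{-1}$. For either order of the angles,
$$S_{\theta,\theta'}v=\sum_{\boldsymbol\omega}c_{\boldsymbol\omega}\,e^{-\dot{\boldsymbol\omega}z}\Delta_{\boldsymbol\omega}v,\qquad c_{\boldsymbol\omega}\in\mathbb Q,\quad c_\emptyset=1, \tag{1.1.4}$$
where the letters have arguments between $\theta$ and $\theta'$. By (F), there are finitely many nonzero terms of bounded length. These operators are multiplicative on tensor products. For angles in an interval of length $<\pi$ we have $S_{\theta,\theta''}=S_{\theta',\theta''}S_{\theta,\theta'}$.

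### 1.2. The module of resurgent functions

**Formal series.** Put
$$\mathbb P=\bigcup_n\mathbb C((z^{-1/n})),\qquad \mathsf N=\mathbb C[z^\alpha\ (\alpha\in\mathbb C),\ \log z].$$
"Laurent series" means an element of $\mathbb C((z^{-1}))$. For a $\mathbb C[z^{\mathbb Q}]$-algebra $F$ put $F_{\mathsf N}=F\otimes_{\mathbb C[z^{\mathbb Q}]}\mathsf N$. It is a free $F$-module on monomials $z^\alpha\log^kz$, with $\alpha$ running over representatives of $\mathbb C/\mathbb Q$. So its elements have *coefficients* in $F$.

On $\mathbb P_{\mathsf N}$ let $(Tf)(z)=f(ze^{-2\pi i})$. The Jordan decomposition of $T$ shows that the coefficients of $f$ lie in the $\mathsf N$-span of the $T^mf$.

**Microfunctions.** A *regular major* is a finite sum $\check f=\sum w^\alpha(\log w)^kh_{\alpha,k}(w)$ with the $h_{\alpha,k}$ holomorphic at $0$. A *regular microfunction* $f$ is the class of such a sum modulo functions holomorphic at $0$. Its *minor* is $\hat f(w)=\check f(w)-\check f(we^{-2\pi i})$. Put
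$$f_\theta^R(z)=\int_C\check f(w)e^{-zw}dw+\int_{\epsilon e^{i\theta}}^{Re^{i\theta}}\hat f(w)e^{-zw}dw, \tag{1.2.1}$$
where $C$ is the circle $|w|=\epsilon$, $\theta-2\pi\le\arg w\le\theta$, and $\epsilon<R$ are small.

It is classical [É1, Ma] that (1.2.1) has an asymptotic expansion in $\mathbb P_{\mathsf N}$ for $|\arg z+\theta|<\pi/2$. The expansion is independent of $\theta$ and $R$, and it determines $f$. We identify $f$ with its expansion. Then $T$ acts on majors by $w\mapsto we^{2\pi i}$.

Paths will be piecewise smooth and straight near their ends.

**Definition 1.2.2.** A regular microfunction $f$ is *resurgent* if for every $L$ there is a finite set $\Omega_L\subset\mathbb C$ with the following properties. Each branch of $\hat f$ continues along every path of length $<L$ that starts at $0$ and otherwise avoids $\Omega_L$. If such a path is allowed to end at $b\in\Omega_L$, the continuation is a regular major in $w-b$. We write $\mathcal R\subset\mathbb P_{\mathsf N}$ for the space of resurgent microfunctions.

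The first property is endless continuability in the sense of [KaSa, Def. 1.1].

For $f\in\mathcal R$, continue $\hat f$ along $\arg w=\arg\omega$ towards $\omega$, passing to the right of intermediate singular points. Let $\Delta^+_\omega f$ be the class of $\hat f(\omega+w)$, with $\arg w=\arg\omega-\pi$ on the incoming segment. Écalle's alien derivatives $\Delta_\omega$ are then defined by (1.1.3); see [Sa].

**Proposition 1.2.3.** *$\mathcal R$ is an alien module.*

*Proof:* The minor of $\Delta^+_\omega f$ is a difference of two continuations of $\hat f$, so $\Delta_\omega^+f\in\mathcal R$. The relation with $T$ follows from the definition.

Iterating, $\Delta^+_{\omega_k}\cdots\Delta^+_{\omega_1}f$ is a signed sum of singularities of $\hat f$ at $\dot\omega_1+\dots+\dot\omega_k$. They are reached along paths of length arbitrarily close to $|\omega_1|+\dots+|\omega_k|$. So if a word of length $\le L$ in the $\Delta^+$ does not kill $f$, all its partial sums lie in $\Omega_{L+1}$. By (1.1.3) the same holds for words in the $\Delta$. This gives (F). ∎

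The *sheaf of resurgent functions* is the generalized perverse sheaf $\mathcal Res=\bigoplus_ae^{-az}\mathcal R$, with the operators $e^{-\omega z}\Delta_\omega$. A morphism $\Phi\to\mathcal Res$ is the same as a morphism $\Phi\to\mathcal R$ of ungraded alien modules.

### 1.3. A criterion for resurgence

**Summations.** Put $\varphi=-\arg z$. For an open interval $I$ let $\Sigma(I)\subset\widetilde{\mathbb C}$ be the sector $\varphi\in I$. Let $\mathscr M(I)$ be the ring of holomorphic functions on $\Sigma(I)$, defined for large $|z|$ and bounded by a power of $|z|$. Put
$$\mathscr B(I)=\varprojlim_{J\Subset I,\ L>0}\mathscr M(J)\big/\{g: g=O(e^{-L|z|})\}.$$
We write $b\sim f$ if the representatives of $b\in\mathscr B(I)$ have asymptotic expansion $f$.

For $j\in\mathbb Z$ let
$$\theta_j=j\pi/3,\qquad I_j=(\theta_j-\pi/4,\ \theta_j+\pi/4),\qquad \Sigma_j=\Sigma(I_j),\qquad S_j=S_{\theta_j,\theta_{j+1}}.$$
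For the words occurring in $S_j$,
$$|e^{-\dot{\boldsymbol\omega}z}|\le e^{-\|\boldsymbol\omega\||z|/2}\quad\text{on }\Sigma_j\cap\Sigma_{j+1}. \tag{1.3.1}$$

**Definition 1.3.2.** A *summation* on an alien module $M$ is a family of linear maps $s_j:M\to\mathscr B(I_j)$ such that:

(S1) $s_j(Tv)(z)=s_{j+6}(v)(ze^{-2\pi i})$;

(S2) $s_j(v)=s_{j+1}(S_jv)$ in $\mathscr B(I_j\cap I_{j+1})$.

In (S2), $s_{j+1}$ is applied termwise. The series converges by (F) and (1.3.1).

**Theorem 1.3.3.** *(a) The functions $f^R_{\theta_j}$, $R\to\infty$, with the path in (1.2.1) passing to the right of singular points, define a summation on $\mathcal R$.*

*(b) Every summation on an alien module $M$ is induced from this one by a unique morphism $\pi:M\to\mathcal R$. In particular $s_j(v)\sim\pi(v)$.*

We call the summation in (a) *canonical*. Part (a) is the classical Stokes formula; cf. [CNP, Sa].

*Proof:* (a) Condition (S1) is clear. By Cauchy's theorem, a path on the right of $\ell_\phi$ can be replaced by a path on its left, together with Hankel contours at the singular points $\omega$ leaving to the left of $\ell_\phi$. These contours give the integrals (1.2.1) for $e^{-\omega z}\Delta^+_\omega f$. So crossing the direction $\phi$ applies $\mathrm{St}_\phi$.

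Fix $R$, rotate the path from $\theta_j$ to $\theta_{j+1}$, and discard words of length $>R$. By (F), only finitely many crossings contribute. On $\Sigma_j\cap\Sigma_{j+1}$, the discarded terms and the contributions from the ends of the contours are $O(e^{-R|z|/3})$. This proves (S2).

(b) Uniqueness is clear. We construct $\pi$ in four steps.

*Step 1: majors.* For $\theta\in\mathbb R$ put $\sigma_\theta(v)=s_j(S_{\theta,\theta_j}v)$ on $I_j\cap(\theta-\pi/2,\theta+\pi/2)$. All the exponentials involved decay there. By (S2), these definitions agree on overlaps, and $\sigma_\theta=\sigma_{\theta'}S_{\theta,\theta'}$ wherever both sides are defined.

Let $g$ represent $\sigma_\theta(v)$ near a direction $\varphi$ with error $O(e^{-L|z|})$. The integral
$$\beta(w)=-\frac1{2\pi i}\int_{z_0}^{\infty e^{-i\varphi}}g(z)e^{wz}dz \tag{1.3.4}$$
is holomorphic for $|\arg w-\varphi+\pi|<\pi/2$. Moving $\varphi$ continues it analytically. Changing $g$ or $z_0$ adds a function holomorphic for $|w|<L$.

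As $\varphi$ runs over $(\theta-\pi/2,\theta+\pi/2)$, these integrals, successively corrected by such functions, glue on the disc $|w|<L$ cut along $\ell_\theta$. Let $L\to\infty$ and correct by polynomials, as in Mittag-Leffler's theorem. We obtain a holomorphic function $B_\theta v$ on $\mathbb C\setminus\ell_\theta$, unique modulo entire functions. We place it on the sheet $\theta-2\pi<\arg w<\theta$.

Multiplication of $g$ by $e^{-az}$ translates $\beta$ by $a$. Hence for $|\theta-\theta'|\le\pi/3$ we have, outside the closed sector between $\ell_\theta$ and $\ell_{\theta'}$,
$$(B_\theta v)(w)\equiv\sum_{|\dot{\boldsymbol\omega}|<L}c_{\boldsymbol\omega}\,(B_{\theta'}\Delta_{\boldsymbol\omega}v)(w-\dot{\boldsymbol\omega}) \tag{1.3.5}$$
modulo functions holomorphic for $|w|<L$. The omitted terms have their cuts outside this disc.

By (F), for small $L$ only the empty word contributes, whatever $\theta$ and $\theta'$ are. So the $B_\theta v$ glue, modulo functions holomorphic at $0$, to a function $\check v$ on a neighbourhood $|w|<\epsilon$ in $\widetilde{\mathbb C}$. By (1.3.4), $\check v$ has at most polynomial growth at $0$ in each sector of bounded opening. By (S1), continuation around $0$ corresponds to $T$, so the branches of $\check v$ span a finite-dimensional space. Thus $\check v$ is a regular major. Let $\pi(v)$ be its class.

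*Step 2: endless continuation.* Let
$$\Omega_L=\{\dot{\boldsymbol\omega}:\ \|\boldsymbol\omega\|\le4L,\ \Delta_{\boldsymbol\omega}v\ne0\}.$$
This set is finite. Take a path $w(t)$ of length $<L$, parametrized by arc length, which starts near $0$ and stays at distance $\ge\eta>0$ from $\Omega_L$.

We represent the continuation of $\check v$ as a function holomorphic on a disc containing the rest of the path, plus finitely many terms
$$c\,(B_{\theta_j}\Delta_{\boldsymbol\omega}v)(w-a),\qquad a=\dot{\boldsymbol\omega}\in\Omega_L.$$
For each term we require that the direction of $a-w(t)$ lie strictly between $\theta_{j-1}$ and $\theta_{j+1}$, and that
$$\|\boldsymbol\omega\|\le2\big(|a-w(t)|+t\big).$$
The right side is nondecreasing in $t$. At the start there is a single term $B_{\theta_j}v$.

When the direction of $a-w$ reaches $\theta_{j\pm1}$, we rewrite the term by (1.3.5), taking $\theta'=\theta_{j\pm1}$ and a large disc. This appends words $\boldsymbol\omega'$ whose letters make angles $\le\pi/3$ with $a-w$. Therefore the new centres $a'=a+\dot{\boldsymbol\omega}'$ satisfy
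$$|a'-w|\ge|a-w|+\|\boldsymbol\omega'\|/2,$$
and both requirements are preserved.

A new term with $|a'-w|>L$ is holomorphic in the disc of radius $L$ about $w$, because its cut points away from $w$. We add it to the holomorphic part. Every other nonzero term has a word of length $\le4L$, so $a'\in\Omega_L$. Moreover, $a'-w$ is at distance at least $\eta/2$ from the two rays at which the new term must be rewritten. So each new term persists for time at least $\eta/2$, and the procedure reaches the end of the path after finitely many rewritings.

If the path ends along a segment at $b\in\Omega_L$, the terms with $a=b$ are not rewritten on that segment, and the other terms are holomorphic at $b$. So the continuation is a regular major at $b$. The minor is the difference of two branches of $\check v$ related by a small loop. Hence $\pi(v)\in\mathcal R$.

*Step 3: alien derivatives.* Fix $\phi$ and $L$. By (F), if $\theta<\phi<\theta'$ are close enough to $\phi$, then (1.3.5) reads
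$$B_\theta v\equiv B_{\theta'}v+\sum_{\arg\omega=\phi,\ |\omega|<L}(B_{\theta'}\Delta^+_\omega v)(w-\omega).$$
The right side gives the continuation of $\check v$ across $\ell_\theta$ into $\theta<\arg w<\phi$, that is, to the right of $\ell_\phi$. The other branch $\check v(we^{-2\pi i})$ in the minor is $B_\theta v$ itself, which is holomorphic along $\ell_\phi\setminus\{0\}$. So the singularity of the minor at $\omega$ is that of the term indexed by $\omega$. Thus $\Delta^+_\omega\pi(v)=\pi(\Delta^+_\omega v)$, and $\pi$ is a morphism.

*Step 4: inversion.* Let $g$ represent $s_j(v)$ on $\Sigma(J)$ with error $O(e^{-L|z|})$. On a smaller sector, Cauchy's formula expresses $g$ as $\int\beta(w)e^{-zw}dw$ along an open Hankel contour. Cut the contour at $|w|=L/2$, replace $\beta$ by $B_{\theta_j}v$, and collapse the contour onto the cut. Each operation costs $O(e^{-cL|z|})$, with $c>0$ independent of $L$.

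By (1.3.5) and (F), inside $|w|<L$ the cut can be moved freely in a small angle to the right of $\ell_{\theta_j}$. There the jump across it is the minor of $\pi(v)$. So the collapsed integral is $\pi(v)^{L/2}_{\theta_j}$, up to an error of the same size. Hence $s_j(v)$ is the canonical sum of $\pi(v)$. ∎

**Corollary 1.3.6.** *$\mathcal R$ is an $\mathsf N$-subalgebra of $\mathbb P_{\mathsf N}$. The $\Delta_\omega$ are $\mathsf N$-linear derivations, and the canonical $s_j$ are homomorphisms of $\mathsf N$-algebras. Moreover $\mathcal R=\mathcal K_{\mathsf N}$, where $\mathcal K=\mathcal R\cap\mathbb P$.*

*Proof:* Apply (b) to the product summation on $\mathcal R\otimes\mathcal R$, and to the tautological summation on $\mathsf N$ with all $\Delta_\omega=0$. The last claim holds because $\mathcal R$ is a $T$-stable $\mathsf N$-module. ∎

## 2. Alien differential equations: existence theory

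### 2.1. The existence theorem

Call a subring $F\subset\mathcal K$ containing $\mathbb C[z^{\mathbb Q}]$ *stable* if $F_{\mathsf N}$ is an alien submodule of $\mathcal R$. Call a field containing $\mathbb C$ *small* if its transcendence degree over $\mathbb C$ is less than $\mathfrak c=2^{\aleph_0}$. A *ground field* is a small, stable, algebraically closed subfield of $\mathcal K$. Corollary 2.2.3 will show that every countable subset of $\mathcal K$ lies in one.

Consider finitely or countably many indeterminates $y_i$ with *weights* $d_i\ge0$, such that each set $Y_d=\{y_i:d_i\le d\}$ is finite. For a stable ring $F$, let $E$ be an algebraic closure of the fraction field of $F[y]$. Let $E_d\subset E$ consist of the elements algebraic over $F[Y_d]$.

**Definition 2.1.1.** An *alien system* over $F$ is a family
$$g_{i,\omega}\in(E_{d_i+|\omega|})_{\mathsf N},\qquad\omega\text{ principal},$$
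such that for each $i$ and $L$ only finitely many $g_{i,\omega}$ with $|\omega|\le L$ are nonzero. A *solution* is an $F$-embedding $\iota:E\to\mathcal K$ such that the $\iota(y_i)$ are Laurent series and
$$\Delta_\omega\,\iota(y_i)=\iota(g_{i,\omega})\quad\text{for all } i \text{ and all principal }\omega .$$

The finiteness condition is necessary by Proposition 1.2.3. With finitely many unknowns one can take all $d_i=0$, and then it is the only condition. Since $\iota$ is an embedding, the $\iota(y_i)$ are algebraically independent over $F$.

**Theorem 2.1.2.** *(a) Every alien system over a ground field $F$ has a solution.*

*(b) Let $A\subset E_0$ be a finitely generated étale $F[Y_0]$-algebra. Let $\iota_0:A\to\mathbb P$ be an $F$-homomorphism taking $Y_0$ to Laurent series. Then the solution can be chosen to agree with $\iota_0$ to any given order in $z^{-1}$ on any given finite subset of $A$.*

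**The alien algebra of a system.** For principal $\omega$, the derivation $\Delta_\omega$ of $F_{\mathsf N}$ extends uniquely to $E_{\mathsf N}$ with $\Delta_\omega y_i=g_{i,\omega}$. It maps $E_d$ into $(E_{d+|\omega|})_{\mathsf N}$.

Let $T$ be any automorphism of $E$ that extends $T|_F$ and fixes the $y_i$. It has finite orbits. Define the remaining derivations by $\Delta_{\omega e^{2\pi ik}}=T^{-k}\Delta_\omega T^k$.

**Lemma 2.1.3.** *With these operators, $E_{\mathsf N}$ is an alien algebra.*

*Proof:* We check (F) for $e\in E$ and words of length $\le L'$. Choose $d$ and a finite $T$-stable set $W\subset F$ with $e$ algebraic over $\mathbb C(z,W,Y_d)$. Put $L=d+L'$. Enlarge $W$ so that each $g_{i,\omega}$ with $d_i+|\omega|\le L$ has coefficients algebraic over $\mathbb C(z,W,Y_{d_i+|\omega|})$. Only finitely many of these $g_{i,\omega}$ are nonzero.

Let $H_r\subset E$ be the algebraic closure of the field generated over $\mathbb C(z)$ by $Y_r$ and by the coefficients of the $\Delta_{\boldsymbol\omega}f$ with $f\in W$, $\|\boldsymbol\omega\|\le r$. It is $T$-stable.

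Suppose $r+|\omega|\le L$. Checking on generators gives $\Delta_\omega H_r\subset(H_{r+|\omega|})_{\mathsf N}$. It also shows that $\Delta_\omega$ kills $H_r$, unless $\dot\omega$ indexes one of the nonzero $g_{i,\omega}$ above, or is among the finitely many points given by (F) for $W$ and $L$. Since $e\in H_d$, condition (F) follows. ∎

### 2.2. Reduction to a gluing problem

**Algebraic functions.** We use the following quantitative form of Hensel's lemma.

**Lemma 2.2.1.** *Let $P(y,t)$ be a polynomial over $\mathbb P$ in finitely many variables, and let $(\hat\eta,\hat t)$ be a point over $\mathbb P$ where $P=0$ and $\partial_tP\ne0$. Replace the coefficients of $P$ by holomorphic functions uniformly asymptotic to them on a sector. Let $N$ be large, and let $p$ be the truncation of $\hat\eta$ modulo $z^{-N-1}$. Then for large $|z|$ there is a holomorphic root $t(z,\eta)$ on the tube $|\eta-p(z)|<|z|^{-N}$ with the following properties, for some $C$.*

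*(1) The root and its first $\eta$-derivatives are $O(|z|^C)$. No other root lies within distance $|z|^{-C}$ of it.*

*(2) Changing the coefficients by $O(e^{-L|z|})$ changes it by $O(|z|^Ce^{-L|z|})$.*

*(3) If $\eta(z)\sim\hat\eta'$ and $\hat\eta'\equiv\hat\eta\bmod z^{-N-1}$, then $t(z,\eta(z))$ is asymptotic to the root of $P(\hat\eta',\cdot)$ near $\hat t$.*

*Proof:* Start Newton's method from a long truncation $t_0$ of $\hat t$. For a fixed $k$, on the tube we have $|\partial_tP(\eta,t_0)|\ge|z|^{-k}$, and all derivatives of $P$ near $t_0$ are $O(|z|^k)$. Meanwhile $P(\eta,t_0)=O(|z|^{-K})$, where $K$ tends to infinity with $N$ and the length of the truncation. This gives the root, and implicit differentiation gives (1) and (2). Starting from longer truncations of the formal root gives (3). ∎

Let $A\subset\mathbb P$ be a subring and $s:A\to\mathscr B(I)$ a homomorphism with $s(a)\sim a$. Then $s$ extends uniquely, with the same property, to the algebraic closure of $A$ in $\mathbb P$. Indeed, an element with a nonzero expansion in $\mathbb P$ is invertible, and Lemma 2.2.1 lifts simple roots uniquely.

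**Proposition 2.2.2.** *Consider an alien system over a stable ring $F$, and an $F$-embedding $E\subset\mathbb P$ under which the $y_i$ are Laurent series. Let $u_{i,j}\in\mathscr B(I_j)$ satisfy $u_{i,j}\sim y_i$ and depend, as functions on the $z$-plane, only on $j$ modulo $6$. Let $s_j:E_{\mathsf N}\to\mathscr B(I_j)$ be the resulting extension of the canonical summation of $F_{\mathsf N}$, with $s_j(y_i)=u_{i,j}$. If*
$$u_{i,j}=s_{j+1}(S_jy_i)\qquad(0\le j\le5),$$
*then the embedding is a solution.*

*Proof:* Give $E$ the automorphism $T$ induced from $\mathbb P$, and apply Lemma 2.1.3. In each of (S1) and (S2), the two sides are homomorphisms on $E$ with the same asymptotic expansions. They agree on $F[y]$, where for (S2) we take $0\le j\le5$. By the uniqueness just noted they agree on $E$. Conjugation by $T$ gives (S2) for all $j$. By Theorem 1.3.3(b), the inclusion $E_{\mathsf N}\subset\mathbb P_{\mathsf N}$ is a morphism into $\mathcal R$. ∎

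**Corollary 2.2.3.** *$\mathcal K$ is an algebraically closed field. A small subfield of transcendence degree $\kappa$ lies in a smallest ground field, whose transcendence degree is at most $\max(\kappa,\aleph_0)$.*

*Proof:* Apply the proposition to $F=\mathcal K$ with no unknowns. For the second claim, adjoin $z$ and the coefficients of all $T^m\Delta_{\boldsymbol\omega}f$, with $f$ in a transcendence basis, and take the algebraic closure. ∎

**Two linear lemmas.** The first is a form of the Cauchy–Heine construction. Here $j\in\mathbb Z/6$, and the $\Sigma_j$ are viewed in the $z$-plane.

**Lemma 2.2.4.** *For $\rho\ge1$ and an integer $N\ge0$ there is a linear operator $\mathsf K_N$ with the following property. It takes holomorphic functions $J_j=O(|z|^{-N-1})$ on $\Sigma_j\cap\Sigma_{j+1}\cap\{|z|>\rho\}$ to holomorphic functions $u_j$ on $\Sigma_j\cap\{|z|>\rho\}$ such that*
$$u_j-u_{j+1}=J_j,\qquad \sup|z^Nu_j|\le C\max_k\sup|z^{N+1}J_k| .$$
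*The constant $C$ is absolute.*

*Proof:* Multiplying by $z^N$, we may assume $N=0$. Take a partition of unity $\chi_j(\varphi)$ subordinate to the $I_j$, and put $\tilde u_j=\chi_{j+1}J_j-\chi_{j-1}J_{j-1}$. These functions have the required differences. The $\bar\partial\tilde u_j$ glue to a function on $|z|>\rho$ bounded by an absolute constant times $|z|^{-2}\max_k\sup|zJ_k|$. Subtract its Cauchy transform from each $\tilde u_j$. The estimate follows because $\int_{|t|>1}|t|^{-2}|t-z|^{-1}dA(t)$ is bounded in $z$. ∎

Consequently, suppose functions $u_j\in\mathscr M(I_j)$ have differences $J_j$ that are $O(|z|^{-N})$ for all $N$. Then they have a common Laurent expansion, uniformly on the $\Sigma_j$. Indeed, the $u_j-(\mathsf K_NJ)_j$ glue to a function meromorphic at infinity.

**Lemma 2.2.5.** *Let $r_n\ge2$ satisfy $r_{n+1}\ge r_n+2$, and let $u^n$ be holomorphic on $\Sigma_j\cap\{|z|>r_n-1\}$. Suppose that for every $L$ we have $|u^n-u^{n-1}|\le e^{-Lr_n}$ on this set for all large $n$. Put $u=u^n$ for $r_n\le|z|<r_{n+1}$, and suppose $u$ is bounded by a power of $|z|$. Then for all $J\Subset I_j$ and $L$, the function $u$ differs from an element of $\mathscr M(J)$ by $O(e^{-L|z|})$. So it defines an element of $\mathscr B(I_j)$.*

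*Proof:* Choose $J\Subset J'\Subset I_j$. Let $\gamma_n$ be the arc $|t|=r_n$ in $\Sigma(J')$, oriented counterclockwise. With $\mu=2Le^{i\theta_j}$, put
$$h(z)=\sum_n\frac1{2\pi i}\int_{\gamma_n}e^{\mu(t-z)}\,(u^n-u^{n-1})(t)\,\frac{dt}{t-z}.$$
Deforming $\gamma_n$ away from $z$ by at most $1/2$, we bound the $n$th term on $\Sigma(J)$ by
$$Cr_n\,e^{2L(r_n+1)}\sup|u^n-u^{n-1}|\cdot e^{-L|z|}.$$
Here the supremum is over the part of $\Sigma(J')$ within distance $1/2$ of $\gamma_n$. The series converges, and $h=O(e^{-L|z|})$. The jumps of $h$ cancel those of $u$, so $u+h$ is holomorphic. ∎

### 2.3. Proof of Theorem 2.1.2

It suffices to prove (b), since for (a) one can take $A=F[Y_0]$. Until the last paragraph we assume that $F$ has an at most countable transcendence basis $x_1,x_2,\dots$ over $\mathbb C$.

**Truncations of the system.** For an integer $n\ge0$, let $\mathcal E_n\subset E_n$ be the set of coefficients of the $\Delta_{\boldsymbol\omega}y_i$, where $\boldsymbol\omega$ is a nonempty word of principal letters and $d_i+\|\boldsymbol\omega\|\le n$. It is finite by Lemma 2.1.3.

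For $e\in\mathcal E_n$ fix an irreducible polynomial $P_e\in F[y,t]$ with $P_e(y,e)=0$. If $e$ is a coefficient of $\Delta_{\boldsymbol\omega}y_i$, then $e\in E_{d_i+\|\boldsymbol\omega\|}$. So $P_e$ involves only the $y_k$ with $d_k\le d_i+\|\boldsymbol\omega\|$.

Let $A_n\subset E$ be generated by $A$, by $Y_n$, and by $e$ and $1/\partial_tP_e(y,e)$ for $e\in\mathcal E_n$. It is étale over $F[Y_n]$, being a component of a tensor product of étale algebras.

By Chevalley's theorem, a point of $A_n[Y_{n+1}]$ over $\mathbb P$ extends to $A_{n+1}$ whenever a certain nonzero element of $F[Y_{n+1}]$ does not vanish at it. Write that element as a polynomial in the new variables, and let $q_n\in F[Y_n]$ be a nonzero coefficient. Then every $F$-homomorphism $A_n\to\mathbb P$ not killing $q_n$ extends to $A_{n+1}$, with the new variables sent to complex constants.

Let $Q_n$ be the product of $q_n$ with the Wronskian, for $d/dz$, of all monomials of degree $\le n$ in $x_1,\dots,x_n$ and $Y_n$. This is a nonzero differential polynomial in $Y_n$ over $\mathbb P$. We will use the classical fact [Ko, Ch. II] that a nonzero differential polynomial cannot vanish on all tuples of polynomials in $z^{-1}$.

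**Approximate solutions.** We construct by induction integers $N_n$, with $N_{n+1}>N_n$, radii $\rho_n\ge1$, with $\rho_{n+1}\ge\rho_n+2$, and the following data.

1. A tuple $p^n$ of Laurent polynomials indexed by $Y_n$. It defines a *ball* and a *tube*
$$\mathbf B_n=p^n+z^{-N_n-1}\mathbb C[[z^{-1}]]^{Y_n},\qquad \mathbf T_n=\{(z,\eta):|z|>\rho_n,\ |\eta-p^n(z)|<|z|^{-N_n}\}.$$

2. A *branch* over $\mathbf B_n$. By this we mean a continuous family of $F$-homomorphisms $A_n\to\mathbb P$ with $y\mapsto\hat\eta$, for $\hat\eta\in\mathbf B_n$. By Hensel's lemma, a point with Laurent $y$-coordinates lies on a locally unique branch over a small ball.

3. Holomorphic functions on $\mathbf T_n$ over $\Sigma_j\cap\Sigma_{j+1}$, for $0\le j\le5$,
$$G^n_{i,j}(z,\eta)=\sum_{0<\|\boldsymbol\omega\|\le n-d_i}c_{\boldsymbol\omega}\,e^{-\dot{\boldsymbol\omega}z}\,[\Delta_{\boldsymbol\omega}y_i]_n(z,\eta). \tag{2.3.1}$$
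The words and constants are those of $S_j$. The bracket means that each coefficient $e$ is replaced by the root of $P_e$ given by Lemma 2.2.1 on the chosen branch. For this, the coefficients of $P_e$ are replaced by functions (1.2.1) representing their canonical sums on $\Sigma_{j+1}$ with error $O(e^{-(n+1)|z|})$. We put $G^n_{i,j}=0$ if $d_i>n$.

4. Holomorphic tuples $u^n_j=(u^n_{i,j})_{d_i\le n}$ on $\Sigma_j\cap\{|z|>\rho_n\}$, for $j\in\mathbb Z/6$, with graphs in $\mathbf T_n$, such that
$$u^n_{i,j}-u^n_{i,j+1}=G^n_{i,j}(z,u^n_{j+1}). \tag{2.3.2}$$
Their common expansion $\hat u^n$, which exists by Lemma 2.2.4, lies in $\mathbf B_n$ and satisfies $Q_n(\hat u^n)\ne0$.

For $m<n$ we require that the ball, the tube and the branch of stage $n$ project into those of stage $m$, and that $Q_m$ vanish nowhere on $\mathbf B_n$. We also require
$$|G^n_{i,j}-G^m_{i,j}|\le e^{-(m-d_i)|z|/2}\quad\text{on }\mathbf T_n\qquad(d_i\le m<n), \tag{2.3.3}$$
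$$|u^{n+1}_{i,j}-u^n_{i,j}|\le e^{-(n-d_i)\rho_{n+1}/4}\quad\text{for }|z|>\rho_{n+1}\qquad(d_i\le n). \tag{2.3.4}$$

At stage $0$ we have $A_0=A$ and $G^0=0$. Take the branch through $\iota_0$, over a ball so small that all points of the branch approximate $\iota_0$ as required. For $u^0$ take a tuple of Laurent polynomials in this ball with $Q_0(u^0)\neq0$.

**The inductive step.** Suppose stage $n$ is complete. Since $q_n(\hat u^n)\ne0$, the point of the branch over $\hat u^n$ extends to $A_{n+1}$, with constant values for the new variables. Append these constants to $u^n_j$. Call the result $u'_j$ and its expansion $\hat u'$.

Choose $N=N_{n+1}$ large, and let $p^{n+1}$ be the truncation of $\hat u'$ modulo $z^{-N-1}$. This gives $\mathbf B_{n+1}$, the branch and, for large $|z|$, the functions $G^{n+1}$. For large $N$, the requirements on projections and on $Q_n$ hold. None of these choices depends on the radius $\rho=\rho_{n+1}$, which is still free.

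For $m\le n$, compare $G^{n+1}_{i,j}$ with $G^m_{i,j}$. By Lemma 2.2.1, their common terms differ by $O(|z|^Ce^{-(m+1)|z|})$. The finitely many other terms have $\|\boldsymbol\omega\|>(m-d_i)_+$, where $x_+=\max(x,0)$. By (1.3.1) there is therefore $\kappa>0$ such that, on the new tube and for large $|z|$,
$$|G^{n+1}_{i,j}-G^m_{i,j}|\le\exp\Big(-\big(\tfrac12(m-d_i)_++\kappa\big)|z|\Big)\qquad(m\le n,\ d_i\le n+1). \tag{2.3.5}$$
This gives (2.3.3) for large $\rho$.

Choose a tuple $h$ with entries in $z^{-N-1}\mathbb C[z^{-1}]$ such that $Q_{n+1}(\hat u'+h)\ne0$. The coefficient of some power of $z$ in $Q_{n+1}(\hat u'+\epsilon h)$ is then a nonzero polynomial $c(\epsilon)$. Fix $N'>N$ so large that changing the argument by $O(z^{-N'})$ does not affect this coefficient.

We seek $u^{n+1}=u'+\delta$ with
$$\delta=\epsilon h+\mathsf K_{N'}J(\delta),\qquad J_{i,j}(\delta)=G^{n+1}_{i,j}(z,u'_{j+1}+\delta_{j+1})-G^n_{i,j}(z,u^n_{j+1}). \tag{2.3.6}$$
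Here $\delta$ lies in the Banach space of holomorphic tuples on the sets $\Sigma_j\cap\{|z|>\rho\}$ with norm
$$\|\delta\|=\max_{i,j}\ e^{\lambda_i\rho}\sup|z^{N+1}\delta_{i,j}|,\qquad\lambda_i=\tfrac14(n-d_i)_+ .$$
For large $\rho$ and $\|\delta\|\le1$, the graph of $u'+\delta$ lies in the tube. By (2.3.5) with $m=n$ and Lemma 2.2.4,
$$\|\mathsf K_{N'}J(0)\|\le C\max_i\ e^{\lambda_i\rho}\sup_{r>\rho}r^{N'+1}e^{-(2\lambda_i+\kappa)r}\longrightarrow0\qquad(\rho\to\infty).$$

We next bound the Lipschitz constant of the right side of (2.3.6). The term of $G^{n+1}_{i,j}$ indexed by $\boldsymbol\omega$ depends on $\eta_k$ only if $d_k\le d_i+\|\boldsymbol\omega\|$. In that case $\lambda_i-\lambda_k\le\|\boldsymbol\omega\|/4$. By (1.3.1) and Lemma 2.2.1, its $\eta_k$-derivative is $O(|z|^Ce^{-\|\boldsymbol\omega\||z|/2})$. So its contribution to the Lipschitz constant is at most
$$C'e^{(\lambda_i-\lambda_k)\rho}\sup_{r>\rho}r^{C'}e^{-\|\boldsymbol\omega\|r/2}\le C'\sup_{r>\rho}r^{C'}e^{-\|\boldsymbol\omega\|r/4}\longrightarrow0 .$$
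There are finitely many terms, and $C'$ is independent of $\rho$.

Fix $\rho$ large, and then fix $\epsilon$ small with $c(\epsilon)\ne0$. The right side of (2.3.6) is a contraction of the unit ball. Its fixed point gives (2.3.2) at stage $n+1$. The bound $\|\delta\|\le1$ gives (2.3.4) and $\hat u^{n+1}\in\mathbf B_{n+1}$. Finally $\hat u^{n+1}\equiv\hat u'+\epsilon h\bmod z^{-N'}$, so $Q_{n+1}(\hat u^{n+1})\ne0$. This completes the induction.

**Passage to the limit.** The nested balls determine Laurent series $\iota(y_i)$. The compatible branches then determine an $F$-homomorphism $\iota:\bigcup A_n\to\mathbb P$. No $Q_n$ vanishes at $\iota(y)$, so the $x_k$ and the $\iota(y_i)$ are algebraically independent over $\mathbb C$. Hence $\iota$ is injective on $F[y]$, therefore injective, and it extends to an embedding $E\to\mathbb P$.

Put $u_{i,j}=u^n_{i,j}$ for $\rho_n+1\le|z|<\rho_{n+1}+1$ and $n\ge d_i$. For each $m$, the graph of $u_j$ projects into $\mathbf T_m$ for large $|z|$. So $u_{i,j}\sim\iota(y_i)$. By (2.3.4) and Lemma 2.2.5, $u_{i,j}$ defines an element of $\mathscr B(I_j)$.

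By (2.3.2) and (2.3.3), for every $m\ge d_i$,
$$|u_{i,j}-u_{i,j+1}-G^m_{i,j}(z,u_{j+1})|\le e^{-(m-d_i)|z|/2}\qquad(|z|\ge\rho_m+1).$$
By Lemma 2.2.1 and (1.3.1), the function $G^m_{i,j}(z,u_{j+1})$ represents $s_{j+1}(S_jy_i-y_i)$ with error $O(e^{-(m-d_i)|z|/2})$. Since $m$ is arbitrary, $u_{i,j}=s_{j+1}(S_jy_i)$. By Proposition 2.2.2, $\iota$ is a solution.

**Arbitrary ground fields.** The system and $A$ are defined over a ground field $F_0\subset F$ of at most countable transcendence degree. We first construct $\mathfrak c$ solutions over $F_0$ whose components are jointly algebraically independent over $F_0$. This is a tree argument in the manner of Mycielski [My].

At stage $n$, take $2^n$ copies of the truncated system, indexed by binary strings of length $n$, and treat them as a single system. Each copy starts from the data of its parent string. In $Q_n$ include $q_n$ for each copy, and form the Wronskian from monomials in the variables of all copies. The inductive step is unchanged. Each infinite string gives a solution. Finitely many distinct strings are separated at all large stages, so the Wronskians give joint independence.

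Let $b$ be a finite subset of a transcendence basis of $F/F_0$. At most $|b|$ of these solutions can have components algebraically dependent over $F_0(b)$. There are fewer than $\mathfrak c$ such subsets. So some solution has components algebraically independent over $F$.

The ring $F\otimes_{F_0}\overline{F_0(y)}$ is a domain, algebraic over $F[y]$. This solution therefore embeds it in $\mathcal K$, and the embedding extends to $E$ by Corollary 2.2.3. Theorem 2.1.2 is proved. ∎

## 3. Realization theory: sheaves, algebras and fields

### 3.1. The sheaf of resurgent functions is injective

**Removing the monodromy.** Fix a logarithm of each nonzero complex number. On an alien module $M$ we then have $T=e^{2\pi i\Lambda}$, where $\Lambda$ is locally finite and preserves every $T$-stable subspace. Give $\mathsf N$ zero alien derivatives. The $\mathsf N$-linear automorphism $z^\Lambda$ of $M\otimes\mathsf N$ intertwines $1\otimes T$ with $T\otimes T$. Hence the elements $z^\Lambda v$, $v\in M$, are $T$-invariant, and
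$$M\otimes\mathsf N=(M\otimes\mathsf N)^T\otimes_{\mathbb C[z^{\pm1}]}\mathsf N .$$

**Theorem 3.1.1.** *$\mathcal Res$ is an injective cogenerator of the category of generalized perverse sheaves. Every generalized perverse sheaf of countable dimension embeds in $\mathcal Res$.*

*Proof:* It suffices to prove the same statements for $\mathcal R$ and alien modules. Let $M'\subset M$ be alien modules of countable dimension, and let $\pi':M'\to\mathcal R$ be a morphism. We extend it to $M$.

Choose generators $v_1,v_2,\dots$ of $M$. Let $V_d$ be the span of $M'$ and the $T^m\Delta_{\boldsymbol\omega}v_k$ with $k+\|\boldsymbol\omega\|\le d$. Then $V_d$ is $T$-stable, $\dim V_d/M'<\infty$, and $\Delta_\omega V_d\subset V_{d+|\omega|}$. Choose $e_i\in M$ and weights $d_i$ so that the $e_i$ with $d_i\le d$ form a basis of $V_d/M'$. With $y_i=z^\Lambda e_i$ we have
$$V_d\otimes\mathsf N=(M'\otimes\mathsf N)\oplus\bigoplus_{d_i\le d}\mathsf N\,y_i .$$

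Write $\Delta_\omega y_i$ in this decomposition and apply $\pi'$ to its first component. This defines an alien system over a ground field $F$ with $\pi'(M')\subset F_{\mathsf N}$. A solution gives an $\mathsf N$-linear map $M\otimes\mathsf N\to\mathcal R$ that extends $\pi'$ and commutes with the principal $\Delta_\omega$. It commutes with $T$ because the $\iota(y_i)$ are Laurent series. So it is a morphism. If $M'=0$ it is injective, by algebraic independence.

Cyclic alien modules have countable dimension. Hence Zorn's lemma, adjoining one cyclic submodule at a time, shows that $\mathcal R$ is injective. Since every cyclic module embeds in $\mathcal R$, it is also a cogenerator. ∎

Thus (F) is the only constraint on the alien derivatives of resurgent functions, given the relation with $T$. We can now recover the geometric data which [KS, §3.1] ask a generalized perverse sheaf to carry.

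**Corollary 3.1.2.** *Let $\Phi$ be a generalized perverse sheaf, $v\in\Phi_a$ and $L>0$. There is a finite set $\Omega\subset\mathbb C$ with the following property. Let $\gamma$ be a path from $a$ to $b$ of length $<L$ whose interior avoids $\Omega$, with determinations of the argument at its ends. Then there is a unique element $m_{ab}(\gamma)v\in\Phi_b$ such that, for every morphism $\pi:\Phi\to\mathcal R$, its image is the singularity at $b$ of $\widehat{\pi(v)}(w-a)$ continued along $\gamma$.*

*Proof:* The rewriting procedure in Step 2 of the proof of Theorem 1.3.3 produces such an element. Its words and constants do not depend on the summation, hence not on $\pi$. Uniqueness holds because $\mathcal R$ is a cogenerator. ∎

These transports inherit isotopy invariance and the Picard–Lefschetz identities from analytic continuation.

### 3.2. Convolution algebras and cluster perverse sheaves

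**Formal and resurgent points.** Let $A$ be a commutative alien algebra. A *formal point* of $A$ is a $T$-equivariant algebra homomorphism $A\to\mathbb P_{\mathsf N}$. This notion ignores the $\Delta_\omega$. For example, any $T$-fixed point of $\operatorname{Spec}A$ over $\mathbb C$ is a formal point.

A *resurgent point* is a morphism of alien algebras $A\to\mathcal R$. For a commutative convolution algebra, that is, a resurgent perverse sheaf in the terminology of [KS], this is the same as an algebra morphism to $\mathcal Res$.

**Theorem 3.2.1.** *Let $A$ be a commutative alien algebra, finitely generated as a $\mathbb C$-algebra. Every formal point $\iota_0$ of $A$ can be approximated, to any order in $z^{-1}$ on any finite subset of $A$, by resurgent points. If $A$ is a smooth domain, these can be taken injective.*

*Proof:* The ring $\mathbb P_{\mathsf N}$ is a domain. In characteristic zero, the largest ideal contained in a prime ideal and stable under a family of derivations is prime. Apply this to $\ker\iota_0$ and the $\Delta_\omega$. The resulting ideal is $T$-stable, and we pass to the quotient.

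So we may assume that $A$ is a domain and that $\ker\iota_0$ contains no nonzero ideal stable under the $\Delta_\omega$. By Seidenberg's theorem [Se], the ideal of the singular locus of a variety in characteristic zero is stable under all derivations. Hence $\iota_0$ lands in the smooth locus. If $A$ is a smooth domain to begin with, we skip this reduction.

Let $B=(A\otimes\mathsf N)^T\otimes_{\mathbb C[z^{\pm1}]}\mathbb C(z)$. By §3.1, $B$ and $A$ become isomorphic over the fraction field of $\mathsf N$. So $B$ is finitely generated and geometrically integral over $\mathbb C(z)$, and $\iota_0$ gives a smooth point $B\to\mathbb C((z^{-1}))$.

Choose étale coordinates $y_1,\dots,y_r\in B$ at this point and give them weight $0$. The elements $g_{i,\omega}=\Delta_\omega y_i$ form an alien system over the ground field $F=\overline{\mathbb C(z)}$. Apply Theorem 2.1.2(b) to a localization of $B\otimes_{\mathbb C(z)}F$ that is étale over $F[y]$. We get a solution $\iota$ close to $\iota_0$.

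The $\iota(y_i)$ are Laurent series. By uniqueness in Hensel's lemma, $\iota(B)\subset\mathbb C((z^{-1}))$ once $\iota$ is close enough to $\iota_0$. So the induced embedding $A\otimes\mathsf N\to\mathcal R$ commutes with $T$. It commutes with the principal $\Delta_\omega$, because a derivation is determined by its values on a transcendence basis. Hence it commutes with all $\Delta_\omega$. ∎

**Stability data.** Let $\Gamma$ be a lattice with an integral skew form. Let $\mathfrak g=\bigoplus_{\gamma\in\Gamma}\mathbb Ce_\gamma$ be the Poisson algebra with
$$e_\gamma e_\mu=(-1)^{\langle\gamma,\mu\rangle}e_{\gamma+\mu},\qquad\{e_\gamma,e_\mu\}=\langle\gamma,\mu\rangle\,e_\gamma e_\mu .$$
Stability data [KoSo1] consist of a homomorphism $Z:\Gamma\to\mathbb C$ and elements $a_\gamma\in\mathbb Ce_\gamma$, $\gamma\neq0$. They must have the support property: $\|\gamma\|\le C|Z(\gamma)|$ whenever $a_\gamma\ne0$. The Donaldson–Thomas invariants $\Omega(\gamma)$ are defined by $\sum a_\gamma=-\sum\Omega(\gamma)\mathrm{Li}_2(e_\gamma)$.

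**Corollary 3.2.2.** *Let $(Z,a)$ be arbitrary stability data on $\mathfrak g$.*

*(a) The rules*
$$\deg e_\gamma=Z(\gamma),\qquad T=1,\qquad\Delta_\omega=\sum_{Z(\gamma)=\dot\omega}\{a_\gamma,-\}$$
*make $\mathfrak g$ a generalized perverse sheaf and a Poisson algebra for convolution. Its Stokes operators are the automorphisms $\exp\sum_{Z(\gamma)\in\ell_\phi}\{a_\gamma,-\}$ of [KoSo1].*

*(b) For every algebra homomorphism $\xi:\mathfrak g\to\mathbb C$ there is an embedding of convolution algebras $\mathfrak g\to\mathcal Res$ of the form*
$$e_\gamma\longmapsto X_\gamma\in e^{-Z(\gamma)z}\big(\xi(e_\gamma)+z^{-1}\mathbb C[[z^{-1}]]\big).$$
*In particular, if the $\gamma$ with $a_\gamma\ne0$ and $Z(\gamma)\in\ell_\phi$ are pairwise orthogonal, then*
$$\mathrm{St}_\phi X_\mu=X_\mu\prod_{Z(\gamma)\in\ell_\phi}(1-X_\gamma)^{\Omega(\gamma)\langle\gamma,\mu\rangle}.$$

*Proof:* By the support property, only finitely many $\gamma$ with $a_\gamma\ne0$ have $|Z(\gamma)|\le L$, and none has $Z(\gamma)=0$. This gives (F). Hamiltonian vector fields are derivations of both operations, which proves (a). For (b), apply Theorem 3.2.1 to the formal point $\xi$. ∎

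Part (a) gives the cluster perverse sheaf sought in [KS, §3.3]. Part (b) requires no bound on the $\Omega(\gamma)$. The same proof realizes stability data on the Lie algebra of all vector fields on a torus.

### 3.3. The field of resurgent Puiseux series

**A universal property.** An *alien field* is a field containing $\mathbb C$, with $\mathbb C$-linear derivations $\Delta_\omega$, $\omega\in\mathbb C^*$, satisfying (F). No monodromy is part of this structure.

Let $\mathfrak R\subset\mathcal K$ consist of the series all of whose iterated alien derivatives lie in $\mathbb P$. It is a stable subfield. Its algebraic closure in $\mathcal K$ is preserved by all the derivations, so $\mathfrak R$ is algebraically closed. The principal $\Delta_\omega$ make it an alien field.

**Theorem 3.3.1.** *(a) Let $F\subset\mathfrak R$ be a small alien subfield. Every alien field extension of $F$ of cardinality $\mathfrak c$ embeds in $\mathfrak R$ over $F$. In particular, every alien field of cardinality $\mathfrak c$ embeds in $\mathfrak R$.*

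*(b) Up to isomorphism, $\mathfrak R$ is the only alien field of cardinality $\mathfrak c$ with property (a).*

*(c) Every $\mathbb C$-linear isomorphism between small alien subfields extends to an automorphism of $\mathfrak R$. Every small alien subfield $F$ is the fixed field of $\operatorname{Aut}(\mathfrak R/F)$.*

*Proof:* (a) By transfinite induction it suffices to embed an extension generated, as an alien field, by $F$ and one element $f$. Such an extension is again small, as is every intermediate stage of the induction.

By (F), the nonzero elements $\Delta_{\boldsymbol\omega}f$ can be listed in order of nondecreasing length, with finitely many below each bound. Select those that are transcendental over the field generated by $F$ and their predecessors. Call them $y_i$, and let $d_i$ be their lengths. They form a transcendence basis, and $g_{i,\omega}=\Delta_\omega y_i$ is algebraic over $F(Y_{d_i+|\omega|})$.

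By Corollary 2.2.3 there is a ground field $F'$ with $F\subset F'\subset\mathfrak R$. Embed our extension in $E=\overline{F'(y)}$ and solve the system $(g_{i,\omega})$ over $F'$. The field $\iota(E)\subset\mathbb P$ is stable under $T$ and the principal $\Delta_\omega$, so it lies in $\mathfrak R$. The restriction of $\iota$ to our extension commutes with the derivations, since it does so on $F$ and on the $y_i$.

(b), (c) A back-and-forth induction of length $\mathfrak c$, based on (a), gives (b) and the first claim of (c).

Now let $f\notin F$. It remains to find an $F$-embedding of the alien field generated by $F$ and $f$ that moves $f$. If $f$ is algebraic over $F$, send it to another conjugate. This respects the derivations, since they extend uniquely to algebraic extensions. Otherwise, run the proof of (a) with $F'$ chosen to contain $f$. Then $\iota(f)$ is transcendental over $F'$, so $\iota(f)\neq f$. ∎

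**A Nullstellensatz.** Consider fields of characteristic zero with $m$ derivations, not required to commute. Such a field is *existentially closed* if every finite system of differential polynomial equations and inequations over it that is solvable in an extension is solvable in the field itself. These fields are the models of a complete, recursively axiomatized theory with quantifier elimination [MS], [FT, §4].

**Corollary 3.3.2.** *For distinct $\omega_1,\dots,\omega_m\in\mathbb C^*$, the field $(\mathfrak R,\Delta_{\omega_1},\dots,\Delta_{\omega_m})$ is existentially closed. Its first order theory admits quantifier elimination, is decidable, and depends only on $m$.*

*Proof:* Consider a system involving words of at most $r$ letters, with coefficients in a ground field $F\subset\mathfrak R$. Suppose it has a solution $a$ in some extension. Let $H$ be the field generated over $F$ by the $\Delta_{\boldsymbol\omega}a$ with at most $r$ letters. Let $H'$ be the subfield generated by those with fewer than $r$ letters.

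Extend each derivation $\Delta_{\omega_k}:H'\to H$ to a derivation of $H$. The tuple $a$ still solves the system for these derivations. Take a transcendence basis $(y_i)$ of $H/F$, with weights $0$. Put $g_{i,\omega_k}=\Delta_{\omega_k}y_i$, and put $g_{i,\omega}=0$ for all other $\omega$. As in the preceding proof, a solution $\iota$ of this alien system embeds $H$ in $\mathfrak R$ compatibly with the $m$ derivations. Then $\iota(a)$ solves the given system. ∎

The ordinary derivation $d/dz$ is not part of the structure in these two statements.
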